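\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\PP}{\mathbf P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\kk}{\mathbf k}
\newcommand{\ee}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Res}{Res}
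\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\pr}{pr}

\title{Points of fixed degree on toric Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count algebraic points of degree $d$ and bounded height on split
smooth toric Fano varieties over a number field $F$. In dimension at
least $700\log^2(d[F:\Q])$ we obtain, for every big line bundle, the
asymptotic formula which the Batyrev--Manin conjecture predicts for the
$d$-th symmetric power. For given $F$ and $d$, only finitely many
varieties are left out.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a number field, $X$ a smooth projective $F$-variety of
dimension $n$, and $\cL$ a line bundle $L$ on $X$ with an adelic metric.
For each finite extension $E/F$ one has the relative height
\[
H_{\cL,E}\,:\,X(E)\to\R_{>0}.
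\]
Fix $d\ge2$. A closed point $x\in X$ of degree $d$ defines an $F$-point of
$\Sym^dX=X^d/\mathfrak S_d$. The height of this $F$-point with respect to
the induced bundle $\cL^{(d)}$ is $H_{\cL,F(x)}(x)$.

For an open subset $U\subset\Sym^dX$, let $N_d(U,\cL,B)$ be the number
of closed points of degree $d$ which lie in $U$ and have height at most
$B$. If $[E:F]=d$, let $N_E(U,\cL,B)$ be the number of $x\in X(E)$ lying
over these closed points. Then
\begin{equation}\label{fields}
N_d(U,\cL,B)=\sum_{E}\frac{N_E(U,\cL,B)}{|\Aut(E/F)|},
\end{equation}
where $E$ runs over the isomorphism classes of extensions of degree $d$.

\begin{dfn}
Suppose that $X$ is toric and $L$ is big. We write $a(L)$ for the least
real number $a$ such that $aL+K_X$ lies in the effective cone
$\Lambda_{\rm eff}(X)\subset\Pic(X)_\R$. We write $b(L)$ for the
codimension of the smallest face of this cone containing $a(L)L+K_X$.
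\end{dfn}

If $X$ is a split toric Fano variety and $n\ge3$, then $\Sym^dX$ is a
Fano variety with terminal singularities. The map $L\mapsto L^{(d)}$
identifies the real Picard groups, the effective cones and the canonical
classes of the two varieties. Hence the conjecture of Batyrev and Manin
\cite{BM}, in its form for singular varieties (\cite{BT3},
\cite[\S2]{Ya}), predicts that the rational points of $\Sym^dX$ outside a
thin set grow like $cB^{a(L)}(\log B)^{b(L)-1}$. The thin set has to
account for reducible cycles, which give too many logarithms. It also has
to account for the closed subsets formed by cycles on rational curves of
low degree. This leads to the function $N_d(U,\cL,B)$.

For a toric variety over one fixed field, the asymptotic formula is due
to Batyrev and Tschinkel \cite{BT1,BT2}. The difficulty in
\eqref{fields} is uniformity in $E$. Points of degree $d$ on $\PP^n$ were
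counted by Schmidt \cite{Sch1} ($d=2$, $F=\Q$), by Masser and Vaaler
\cite{MV} ($n=1$), and in various ranges with $n>d$ by Gao \cite{Gao},
Widmer \cite{Wi} and Guignard \cite{Gu}. Quadratic points were counted on
$\PP^1\times\PP^1$ by Le Rudulier \cite{LR}. Balestrieri, Destagnol,
Lyczak, Park and Rome \cite{BDLPR} set up the problem for symmetric
squares of general weak Fano varieties and solved it for a family of
quadric surfaces. We prove:

\begin{theo}\label{main}
Let $X$ be a smooth toric Fano variety over $F$ whose torus $T$ is split,
and assume that
\[
n=\dim X\ \ge\ 700\,\bigl(\log (d[F:\Q])\bigr)^2 .
\]
There is a dense open subset $U\subset\Sym^dT$ such that for every
adelically metrized big line bundle $\cL$ on $X$
\[
N_d(U,\cL,B)=c\,B^{a(L)}(\log B)^{b(L)-1}(1+o(1)),\qquad B\to\infty .
\]
The constant is given by the convergent series
\[
c=\sum_E\frac{c_E}{|\Aut(E/F)|},\qquad
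c_E=\lim_{B\to\infty}\frac{N_E(U,\cL,B)}{B^{a(L)}(\log B)^{b(L)-1}}>0 .
\]
For $L=-K_X$ with the standard toric metric, $c_E$ is Peyre's constant
of $X_E$.
\end{theo}

In each dimension there are finitely many split smooth toric Fano
varieties. Hence:

\begin{coro}
For given $F$ and $d$, the Batyrev--Manin asymptotic formula holds for
$\Sym^dX$ for all but finitely many split smooth toric Fano varieties $X$.
\end{coro}

The main step is an estimate with the exact order in $B$ and a saving in
the absolute discriminant $\Delta_E$ which grows linearly with $n$.

\begin{theo}\label{unif}
In the situation of Theorem \ref{main}, for every $\eps>0$ one has
\[
N_E(U,\cL,B)\ll\Delta_E^{-n/330+\eps}\,B^{a(L)}(\log B)^{b(L)-1},
\]
uniformly in $B\ge2$ and in the extension $E/F$ of degree $d$.
\end{theo}

The Fano condition is used only to bound two invariants of the fan. The
same proof therefore gives:

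\begin{theo}\label{powers}
Let $X$ be any split smooth projective toric variety of positive
dimension. There is a constant $C(X)$ such that the conclusion of Theorem
\ref{main} holds for $X^l$ whenever $l\ge C(X)(\log(d[F:\Q]))^2$.
\end{theo}

The numerical constants have not been optimized. Non-split tori and
small dimensions are not covered by our argument.

\medskip
Section 2 contains the two geometric tools. One is a weighted form of
Casagrande's bound for the number of vertices of a smooth Fano polytope.
The other is a construction of Laurent polynomials on $T^d$ which vanish
to high order along the diagonals.

Section 3 collects estimates for Arakelov divisors.

In Section 4 we show that the heights of a point of $U$ with respect to
the boundary divisors are large compared with $\Delta_E$. We also show
that large heights produce a saving in the number of points.

Section 5 completes the proofs. Two computations with cones are placed in
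the Appendix.

\section{Technical theorems on fans}

Let $N$ be a lattice of rank $n\ge 1$, $M$ its dual, and $T$ the split torus
with character lattice $M$. Let $\Sigma$ be a complete regular fan in
$N_\R$, and $e_1,\dots,e_r$ the primitive generators of its rays. For
$\gamma\in\R^r$ and $I\subset\{1,\dots,r\}$ we put
\[
\gamma(I)=\sum_{i\in I}\gamma_i,\qquad |\gamma|=\gamma_1+\dots+\gamma_r,
\qquad e_I=(e_i)_{i\in I}.
\]

\begin{dfn}
Let $\kappa=\kappa(\Sigma)$ be the largest number with the following
property: for each $\gamma\in\R^r_{\ge0}$ there is a $\Z$-basis $e_I$ of
$N$ with $\gamma(I)\ge\kappa|\gamma|$. Clearly $\kappa\ge1/r$. Put
\[
\Theta=\Theta(\Sigma)=\sum_{|I|=n}\det(e_I)^2 .
\]
\end{dfn}

\begin{dfn}
A real number $u$ with $0<u<n$ is {\em $d$-admissible} for $\Sigma$ if
\[
d^2\,\Theta^{1/2}(2u)^k<k!\qquad\text{for all integers $k$ with }n-u<k\le n .
\]
\end{dfn}

For a maximal cone $\sigma$, let $m_\sigma\in M$ be the form equal to $1$
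on the generators of $\sigma$. The toric variety of $\Sigma$ is Fano if
and only if $\la m_\sigma,e_j\ra\le0$ whenever $e_j\notin\sigma$. We then
call $\Sigma$ a {\em Fano fan}.

\begin{theo}\label{third}
For every Fano fan one has $\kappa\ge1/3$.
\end{theo}

Taking $\gamma=(1,\dots,1)$, one recovers the inequality $r\le3n$ of
Casagrande \cite{Ca}. The first two steps of the proof are a weighted
version of \O bro's special facets \cite{Ob} and a lemma of Nill
\cite{Ni}.

\begin{proof}
Given $\gamma\in\R^r_{\ge0}$, choose a maximal cone $\sigma$ containing
$\sum\gamma_je_j$. We may assume that its generators are
$e_1,\dots,e_n$. Let $m_1,\dots,m_n$ be the dual basis, so that
$m_\sigma=\sum m_i$. Divide the indices $j$ into $I_1=\{1,\dots,n\}$,
$I_0$ and $I_-$, according as $\la m_\sigma,e_j\ra$ is $1$, $0$ or
negative. Since $m_\sigma\ge0$ on $\sigma$, we have
$\gamma(I_-)\le\gamma(I_1)$. Hence
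\begin{equation}\label{levels}
|\gamma|\le2\gamma(I_1)+\gamma(I_0).
\end{equation}

For $i\le n$, let $\tau_i\ne\sigma$ be the maximal cone containing all
$e_k$ with $k\le n$, $k\ne i$. Let $e_i'$ be its remaining generator. By
regularity $\la m_i,e_i'\ra=-1$, so
\[
m_{\tau_i}=m_\sigma+\bigl(\la m_\sigma,e_i'\ra-1\bigr)m_i .
\]
If $j\in I_0$ and $\la m_i,e_j\ra<0$, this gives
$\la m_{\tau_i},e_j\ra>0$, and therefore $e_j=e_i'$. For $j\in I_0$ put
\[
P_j=\{i:\la m_i,e_j\ra<0\},\qquad S_j=\{i:\la m_i,e_j\ra\ne0\}.
\]
We have shown that the sets $P_j$ are pairwise disjoint and that the
negative coordinates of $e_j$ equal $-1$. The coordinates of $e_j\neq0$
are integers with sum zero, so $2\le|S_j|\le2|P_j|$.

Choose a total order on $\{1,\dots,n\}$ uniformly at random, and let
$i(j)$ be the first element of $S_j$. For every $j\in I_0$ with
$i(j)\in P_j$, replace $e_{i(j)}$ by $e_j$ in the basis $e_1,\dots,e_n$.
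The replaced vectors are distinct, because the $P_j$ are disjoint. In the
chosen order, the new system has a triangular matrix with diagonal
entries $\pm1$. So it is a $\Z$-basis.

An index $j\in I_0$ enters this basis with probability
$|P_j|/|S_j|\ge1/2$. An index $i\le n$ lies in at most one $P_j$, and it
leaves the basis only if it is first in the corresponding $S_j$. This has
probability at most $1/2$. Thus the maximal weight $W$ of a $\Z$-basis
satisfies $2W\ge\gamma(I_1)+\gamma(I_0)$. Also $W\ge\gamma(I_1)$. Now
\eqref{levels} gives $|\gamma|\le3W$.
\end{proof}

\begin{prop}\label{adm}
If $\Sigma$ is a Fano fan and $n\ge700(\log d)^2$, then $u=n/55$ is
$d$-admissible.
\end{prop}

\begin{proof}
The convex hull $Q$ of the $e_j$ is a simplicial polytope with $r\le3n$
vertices. By regularity, $n!\vol(Q)$ is the number of its facets. By the
upper bound theorem \cite{McM}, this number is at most
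\[
\binom{r-\lceil n/2\rceil}{\lfloor n/2\rfloor}
+\binom{r-\lfloor n/2\rfloor-1}{\lceil n/2\rceil-1}.
\]
Since $\binom pq\le4^q(5/4)^p$, each term is at most
$2^n(5/4)^{5n/2}\le3.5^n$. Further, $|\det e_I|\le n!\vol(Q)$ and
$\binom rn\le(27/4)^n$. Hence $\Theta^{1/2}\le2\cdot9.1^n$.

For $k>54n/55$ we have
\[
\frac{k!}{(2u)^k}\ge\Bigl(\frac{k}{2u\ee}\Bigr)^k
\ge\Bigl(\frac{27}{\ee}\Bigr)^{54n/55}>9.5^n .
\]
Finally $n\ge485\log d$, so $(9.5/9.1)^n\ge d^{20}>2d^2$.
\end{proof}

\begin{prop}\label{admpow}
Let $\Sigma$ be any complete regular fan and $\Sigma^l$ the product of
$l$ copies of it. Then $\kappa(\Sigma^l)\ge\kappa(\Sigma)$. There is
$\eta=\eta(\Sigma)>0$ such that $u=\eta l$ is $d$-admissible for
$\Sigma^l$ whenever $l>2\log d$.
\end{prop}

\begin{proof}
For the first claim, choose a basis in each factor. Next,
$\Theta(\Sigma^l)=\Theta(\Sigma)^l$. Take $\eta<n/2$ with
$(n/4\ee\eta)^{n/2}\ge\ee\,\Theta(\Sigma)^{1/2}$. For $k\ge nl/2$ we get
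\[
k!/(2u)^k\ge(n/4\ee\eta)^{nl/2}\ge\ee^l\,\Theta(\Sigma^l)^{1/2}. \qedhere
\]
\end{proof}

\begin{theo}\label{aux}
Let $u$ be $d$-admissible and let $J\subset\{1,\dots,r\}$ satisfy
$|J|<u$. There exist positive integers $s,t$ with $t\ge2us$ and a nonzero
Laurent polynomial $f_J(x_1,\dots,x_d)\in\Z[M^d]$ such that:

{\rm (i)} for every monomial $x_1^{m_1}\cdots x_d^{m_d}$ of $f_J$ and
every $p$, one has $\la m_p,e_j\ra=0$ for $j\in J$ and
$|\la m_p,e_j\ra|\le s$ for $j\notin J$;

{\rm (ii)} $f_J$ vanishes to order at least $t$ along each diagonal
$x_p=x_q$ of $T^d_\Q$.
\end{theo}

\begin{proof}
Let $M_J\subset M$ be the annihilator of $e_J$. Its rank $k$ satisfies
$n-u<k\le n$. Put
\[
C=\{m\in M_{J,\R}:\ |\la m,e_j\ra|\le1\text{ for all }j\},
\]
and let $\omega$ be the volume of $C$ with respect to the lattice $M_J$.

The map $m\mapsto(\la m,e_j\ra)_j$ embeds $M_J$ in the Euclidean space
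$\R^r$. By the Cauchy--Binet formula, the square of the covolume of the
image is $\sum_{|I|=k}\det(\bar e_I)^2$. Here $\bar e_j$ is the image of
$e_j$ in the dual lattice of $M_J$. Choose $J'\subset J$ such that
$e_{J'}$ is a basis of the real span of $e_J$. If $\det\bar e_I\ne0$,
then $I\cap J=\emptyset$ and $\det e_{I\cup J'}$ is a nonzero integer
multiple of $\det\bar e_I$. So the covolume is at most $\Theta^{1/2}$. By
Vaaler's theorem \cite{Va}, every $k$-dimensional linear section of
$[-1,1]^r$ has volume at least $2^k$. Therefore
\[
\omega\ge2^k\Theta^{-1/2}.
\]

Let $s\to\infty$ and $t=\lceil2us\rceil$. The polynomials satisfying (i)
form a space of dimension $(\omega s^k)^d(1+o(1))$. Fix $p<q$ and
substitute $x_q=x_py$. We obtain a combination of monomials in the $d-1$
remaining $x$-variables, in which the exponent of $x_p$ lies in $2sC$.
There are at most $2^k(\omega s^k)^{d-1}(1+o(1))$ such monomials. Their
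coefficients are Laurent polynomials in $y$ with exponents in $M_J$. We
require each coefficient to vanish to order $t$ at $y=1$. This imposes
$\binom{t+k-1}{k}$ rational linear conditions on it.

Taking all pairs $p<q$, the number of conditions divided by the number
of unknowns is at most
\[
\binom d2\frac{2^k(2u)^k}{\omega\,k!}+o(1)
\le\frac{d^2\Theta^{1/2}(2u)^k}{k!}+o(1).
\]
This is less than $1$ for large $s$. Hence a nonzero solution exists.
\end{proof}

\begin{dfn}\label{defU}
Given a $d$-admissible $u$, fix one $f_J$ for each $J$ with $|J|<u$. Put
\[
f_*=\prod_{|J|<u}\ \prod_{g\in\mathfrak S_d}f_J(x_{g(1)},\dots,x_{g(d)}).
\]
This is a nonzero symmetric function on $T^d$. We define
$U\subset\Sym^dT$ by the condition $f_*\ne0$.
\end{dfn}

\section{Arakelov divisors on number fields}

Let $E$ be a number field and $\delta_E=\log\Delta_E$. For a place $w$,
let $|\cdot|_w$ be the module of the local field $E_w$. For finite $w$,
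let $q_w$ be the order of the residue field. In \ref{ideals} and
\ref{cliff}, implied constants depend only on $[E:\Q]$ and $\eps$.

\begin{dfn}
A {\em divisor} is a family $A=(A_w)$ of real numbers, almost all zero,
with $A_w\in\Z\log q_w$ for finite $w$. Its degree is $\sum A_w$. It is
{\em effective} if all $A_w\ge0$, and {\em integral} if $A_w\in\Z$ for
archimedean $w$. For $z\in E^*$ put $\dv z=(-\log|z|_w)$. Let
\[
H^0(A)=\{z\in E^*: A+\dv z\ge0\}\cup\{0\}.
\]
\end{dfn}

\begin{rem}\label{round}
There are only $O(1)$ elements $z$ for which $\dv z$ has a given finite
part and archimedean components in given intervals of bounded length.
Indeed, their ratios are algebraic integers of bounded degree with
bounded conjugates.
\end{rem}

\begin{lem}\label{ideals}
The number of effective integral divisors of degree at most $\beta$ is
$O(\Delta_E^\eps\ee^\beta)$.
\end{lem}

\begin{proof}
The number of ideals of norm at most $Y$, where $Y\ge1$, is bounded by
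\[
\ee\sum_\fa\exp(-\Nm\fa/Y)=\frac{\ee}{2\pi i}\int_{\operatorname{Re}s=2}
\Gamma(s)\zeta_E(s)Y^s\,ds .
\]
The convexity bound \cite{Ra} gives
$(s-1)\zeta_E(s)\ll\Delta_E^\eps(1+|s|)^{O(1)}$ for
$1-\eps\le\operatorname{Re}s\le2$. Moving the contour to
$\operatorname{Re}s=1-\eps$, we find $O(\Delta_E^\eps Y)$ ideals. The sum
over the archimedean components is a product of geometric series.
\end{proof}

The next statement is a weak form of Groenewegen's arithmetic Clifford
theorem \cite{Gr}. We include a short proof.

\begin{prop}\label{cliff}
If $\beta\ge0$ and $\deg A\le\beta$, then
\[
|H^0(A)|\ll\Delta_E^\eps\exp\bigl(\beta-\tfrac12\min(\beta,\delta_E)\bigr).
\]
\end{prop}

\begin{proof}
The right side is at least $1$ and increases with $\beta$. So we may
assume that $H^0(A)\ne\{0\}$ and $\beta=\deg A$. Let $W$ be the effective
divisor of the different, with archimedean components zero. Its degree is
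$\delta_E$. The theta sum of a lattice is comparable to the number of
lattice points in the unit ball, with constants depending only on the
rank. Thus Poisson summation, that is, the Riemann--Roch formula of
\cite{GS}, gives
\begin{equation}\label{RR}
|H^0(A)|\asymp\ee^{\deg A-\delta_E/2}\,|H^0(W-A)| .
\end{equation}
This proves the claim if $H^0(W-A)=\{0\}$. Applied to $W$, it gives
$|H^0(W)|\ll\Delta_E^{1/2}$.

If $H^0(W-A)\neq\{0\}$, then $\beta\le\delta_E$. For nonzero
$z\in H^0(A)$ and $z'\in H^0(W-A)$, the product $y=zz'$ lies in $H^0(W)$,
and
\[
0\le A+\dv z\le W+\dv y .
\]
The divisor on the right has degree $\delta_E$. By the divisor bound and
\ref{round}, a given $y$ comes from $O(\Delta_E^{2\eps})$ pairs $(z,z')$.
Hence $|H^0(A)|\,|H^0(W-A)|\ll\Delta_E^{1/2+2\eps}$. Together with
\eqref{RR}, this yields $|H^0(A)|^2\ll\Delta_E^{2\eps}\ee^\beta$.
\end{proof}

Now fix $E$ and a finite set $S$ of places containing the archimedean
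ones. Put $E_S=\prod_{w\in S}E_w$ and
\[
\cC=\mathbf A_E^*\Big/E^*\prod_{w\notin S}\mathcal O_w^* .
\]
We write $\cC$ additively. The map $E_S^*\to\cC$ is open and has discrete
kernel. The homomorphism $\deg=-\log|\cdot|:\cC\to\R$ has compact kernel.
We fix a continuous splitting of it and so regard $\R$ as a subgroup of
$\cC$. An integral ideal $\fa$ prime to $S$ has a class $[\fa]\in\cC$ of
degree $\log\Nm\fa$.

\begin{theo}{\rm \cite{He}}\label{hecke}
There is a Haar measure $dg$ on $\cC$ such that for all $G\in C_c(\cC)$
\[
\lim_{y\to+\infty}\sum_{\fa}\frac{G([\fa]-y)}{\Nm\fa}=\int_\cC G\,dg .
\]
\end{theo}

This is Hecke's equidistribution theorem for ideals. It expresses the
fact that the $L$-functions of the characters of $\cC/\R$ are entire,
except for the simple pole of $\zeta_E$.

\section{Heights and discriminants on toric varieties}

From now on $X$ is the split toric variety over $F$ defined by $\Sigma$,
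and we assume that it is projective. Its boundary divisors
$D_1,\dots,D_r$ generate $\Lambda_{\rm eff}(X)$, and $-K_X=\sum D_j$. The
space
\[
V=\Bigl\{\beta\in\R^r:\ \sum\beta_je_j=0\Bigr\}
\]
is dual to $\Pic(X)_\R$ under the pairing $\la D_j,\beta\ra=\beta_j$. Let
$E/F$ be an extension of degree $d$. Implied constants in this section do
not depend on $E$.

\begin{dfn}
For $x\in T(E)$ and a place $w$ of $E$, let $\alpha_{j,w}(x)\ge0$ be the
unique numbers such that
\begin{equation}\label{alpha}
-\log|x^m|_w=\sum_j\la m,e_j\ra\,\alpha_{j,w}(x)\qquad(m\in M)
\end{equation}
and such that the $e_j$ with $\alpha_{j,w}(x)>0$ generate a cone of
$\Sigma$. Since $\Sigma$ is regular, $A_j(x)=(\alpha_{j,w}(x))_w$ is an
effective divisor. Put $\beta_j(x)=\deg A_j(x)$. Let $A_j'(x)$ be the
integral divisor obtained from $A_j(x)$ by rounding down the archimedean
components.
\end{dfn}

By the product formula, $\beta(x)=(\beta_j(x))_j$ lies in $V$. The
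logarithmic height for the standard toric metric on $L$ is
$\la L,\beta(x)\ra$ (see \cite{BT1}). An arbitrary adelic metric differs
from the standard one at finitely many places of $F$, and by bounded
continuous functions. Thus
\begin{equation}\label{height}
\log H_{\cL,E}(x)=\la L,\beta(x)\ra+\sum_{w\in S}g_w(x).
\end{equation}
Here $S$ consists of the places of $E$ over a fixed finite set of places
of $F$, which includes the archimedean ones. The functions $g_w$ are
continuous on $X(E_w)$ and bounded independently of $E$.

Fix a $d$-admissible $u$, and let $f_*$ and $U$ be as in \ref{defU}. Let
$T_U(E)$ be the set of $x\in T(E)$ whose conjugates over $F$ satisfy
$f_*(x^{(1)},\dots,x^{(d)})\ne0$. As $f_*$ vanishes on the diagonals,
such a point generates $E$. So $N_E(U,\cL,B)$ counts the points of
$T_U(E)$ of height at most $B$.

\begin{lem}\label{local}
Let $f=f_J$, $s$ and $t$ be as in \ref{aux}. Let $v$ be a place of $F$,
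and extend $|\cdot|_v$ to $\overline F_v$. Let
$x^{(1)},\dots,x^{(d)}\in T(\overline F_v)$ be the conjugates of
$x\in T(E)$, in any order. Then
\[
\log|f(x^{(1)},\dots,x^{(d)})|_v\le
s\sum_{j\notin J}\sum_{w\mid v}\alpha_{j,w}(x)+c_v .
\]
Here $c_v=O(1)$ for archimedean $v$, and
$c_v=\frac t2\log|\fd_{E/F}|_v$ for finite $v$, where $\fd_{E/F}$ is the
relative discriminant.
\end{lem}

\begin{proof}
Define $\alpha_j(y)$ for $y\in T(\overline F_v)$ as in \eqref{alpha},
using $|\cdot|_v$. Then
$\sum_p\alpha_j(x^{(p)})=\sum_{w|v}\alpha_{j,w}(x)$. If $m$ is one of the
exponents $m_p$ in \ref{aux}(i), then
$\log|y^m|_v\le s\sum_{j\notin J}\alpha_j(y)$. This settles the
archimedean case.

Let $v$ be finite, and let $R$ be the valuation ring of the maximal
unramified extension of $F_v$. The ring
$\mathcal O_E\otimes_{\mathcal O_F}R$ is a product of totally ramified
extensions of $R$. This decomposition divides the $d$ embeddings of $E$
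into blocks $P$. The factor belonging to $P$ has the form $R[\pi_P]$. We
write $\pi_p$ for the image of $\pi_P$ under the embedding $p\in P$. Then
\begin{equation}\label{disc}
|\fd_{E/F}|_v=\prod_P\ \prod_{p<q\text{ in }P}|\pi_p-\pi_q|_v^2 .
\end{equation}

The vector $\sum_j\alpha_j(x^{(p)})e_j$ is the same for all $p\in P$.
Choose a maximal cone $\sigma_P$ containing it. Define $m_P\in M$ by its
values on the generators $e_j$ of $\sigma_P$: these are $s$ for
$j\notin J$ and $0$ for $j\in J$. Put
\[
g=f\cdot\prod_P\prod_{p\in P}x_p^{m_P}.
\]
For $p\in P$ we have
$-\log|(x^{(p)})^{m_P}|_v=s\sum_{j\notin J}\alpha_j(x^{(p)})$. So it
suffices to prove that
$|g(x^{(1)},\dots,x^{(d)})|_v\le|\fd_{E/F}|_v^{t/2}$.

For $p\in P$, let $z_p$ be the coordinate vector of $x_p$ in the affine
chart $\mathbf A^n$ belonging to $\sigma_P$. By \ref{aux}(i), $g$ is a
polynomial in $z_1,\dots,z_d$ with integer coefficients. Let $p\neq q$
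lie in one block. By \ref{aux}(ii), the expansion of $g$ in powers of
$z_p-z_q$ has no terms of degree less than $t$. The coefficients of this
expansion are again integral polynomials.

By the choice of $\sigma_P$, the coordinates of $x$ in its chart lie in
$R[\pi_P]$. Hence there is $\xi_P\in R[Y]^n$ such that $x^{(p)}$ has
coordinates $\xi_P(\pi_p)$ for all $p\in P$. Substitute $z_p=\xi_P(Y_p)$
in $g$. The resulting element of $R[Y_1,\dots,Y_d]$ is divisible by
$(Y_p-Y_q)^t$ for all $p<q$ in a common block. Since this ring is
factorial, it is divisible by the product of these powers. Now set
$Y_p=\pi_p$ and apply \eqref{disc}.
\end{proof}

Silverman's inequality \cite{Si} bounds the height of a generator of $E$
from below in terms of $\Delta_E$; see also the cutoffs of \cite{BDLPR}.
We need a version in which a few very large $\beta_j(x)$ cannot account
for the whole lower bound.

\begin{theo}\label{gap}
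For all $x\in T_U(E)$ one has
\[
\sum_{j=1}^r\min(\beta_j(x),\delta_E)\ge u\,\delta_E-O(1).
\]
\end{theo}

\begin{proof}
Put $J=\{j:\beta_j(x)>\delta_E\}$. If $|J|\ge u$, the claim is clear.
Otherwise
\[
\prod_{g\in\mathfrak S_d}f_J(x^{(g(1))},\dots,x^{(g(d))})
\]
is a nonzero element of $F$. The product formula and \ref{local} give
\[
0\le s\sum_{j\notin J}\beta_j(x)-\frac t2\log\Nm\fd_{E/F}+O(1).
\]
It remains to use $t\ge2us$ and $\log\Nm\fd_{E/F}=\delta_E-d\delta_F$.
\end{proof}

\begin{theo}\label{box}
For $\beta\in\R_{\ge0}^r$, the number of $x\in T(E)$ with
$\beta_j(x)\le\beta_j$ for all $j$ is
\[
\ll\Delta_E^\eps\exp\Bigl(|\beta|-\frac\kappa2\sum_j\min(\beta_j,\delta_E)\Bigr).
\]
\end{theo}

\begin{proof}
Put $\gamma_j=\min(\beta_j,\delta_E)$. Choose a $\Z$-basis $e_I$ with
$\gamma(I)\ge\kappa|\gamma|$, and let $(m_i)_{i\in I}$ be the dual basis.
By \ref{ideals}, the divisors $A_j'=A_j'(x)$, $j\notin I$, can be chosen
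in
\[
\ll\prod_{j\notin I}\Delta_E^\eps\ee^{\beta_j}
\]
ways. Fix a choice which occurs for some $x$. For $i\in I$, formula
\eqref{alpha} reads
\[
\dv x^{m_i}=A_i(x)+\sum_{j\notin I}\la m_i,e_j\ra A_j(x).
\]
Let $C_i$ be the divisor obtained from
$-\sum_{j\notin I}\la m_i,e_j\ra A_j'$ by adding
$\sum_j|\la m_i,e_j\ra|$ to each archimedean component. Then
$C_i+\dv x^{m_i}-A_i(x)$ is effective and has degree $O(1)$. Hence
\[
x^{m_i}\in H^0(C_i),\qquad\deg C_i\le\beta_i+O(1).
\]
By \ref{cliff}, $x^{m_i}$ takes
$O(\Delta_E^\eps\exp(\beta_i-\gamma_i/2))$ values. These coordinates
determine $x$. We multiply the estimates and replace $\eps$ by $\eps/r$.
\end{proof}

\begin{rem}
If $e_I$ only generated a sublattice of finite index, this argument would
lose a factor coming from torsion in the class group of $E$. This is why
$\Z$-bases are needed in Theorem \ref{third}.
\end{rem}

\section{Asymptotic properties of counting functions}

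Let $L$ be big, and write $a=a(L)>0$ and $b=b(L)\ge1$. Let $\Phi$ be the
smallest face of $\Lambda_{\rm eff}(X)$ containing $aL+K_X$. As in
\cite[\S5]{BT1}, we divide the indices into $J=\{j:D_j\in\Phi\}$ and its
complement $I$, and write
\[
aL+K_X=\sum_{j\in J}\lambda_jD_j\quad\text{in }\Pic(X)_\R,\qquad\lambda_j>0 .
\]
The letters $I,J$ keep this meaning from now on. For $\beta\in\R^r$ put
\[
\lambda(\beta)=\sum_{j\in J}\lambda_j\beta_j,\qquad
h(\beta)=|\beta|+\lambda(\beta).
\]
On $V$ we have $h=a\la L,\cdot\ra$. So by \eqref{height}
\[
\ell(x):=a\log H_{\cL,E}(x)=h(\beta(x))+O(1).
\]
We set $Y=a\log B$. The height condition then becomes $\ell(x)\le Y$.

The annihilator of $\Phi$ is the $b$-dimensional space
\[
V_0=\{\beta\in V:\beta_j=0\text{ for }j\in J\}\subset\R^I .
\]
A supporting form of $\Lambda_{\rm eff}(X)$ which cuts out $\Phi$ gives a
vector $\beta^*\in V_0$ with $\beta_i^*>0$ for all $i\in I$. We normalize
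it by $|\beta^*|=1$, and put $V_1=\{\beta\in V_0:|\beta|=0\}$.

\begin{theo}\label{uniform}
Let $u$ be $d$-admissible and $U$ as in \ref{defU}. Then, uniformly in
$B\ge2$ and in the extension $E/F$ of degree $d$,
\[
N_E(U,\cL,B)\ll\Delta_E^{-\kappa u/2+\eps}B^a(\log B)^{b-1}.
\]
\end{theo}

\begin{proof}
Let $\kk\in\Z_{\ge0}^r$. Suppose that the cube $\kk+[0,1)^r$ contains
$\beta(x)$ for some $x\in T_U(E)$ with $\ell(x)\le Y$. Then this cube
meets $V$, and $h(\kk)\le Y+O(1)$. By \ref{gap},
\[
\sum_j\min(k_j+1,\delta_E)\ge u\delta_E-O(1).
\]
By \ref{box}, the cube accounts for
$O(\Delta_E^{-\kappa u/2+\eps}\ee^{|\kk|})$ points. Now sum over $\kk$,
using Proposition \ref{cubes} with $R=0$.
\end{proof}

\begin{theo}\label{fixed}
For each $E$, the limit
\[
c_E=\lim_{B\to\infty}N_E(U,\cL,B)\big/B^a(\log B)^{b-1}
\]
exists and is positive. If $e_I$ spans $N_\R$, then the points of
$T(E)\setminus T_U(E)$ of height at most $B$ number
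$o(B^a(\log B)^{b-1})$.
\end{theo}

For the whole of $T(E)$ and the standard metric, the limit was obtained
in \cite[Corollary 1.5]{BT1}. We cannot simply quote that result, because
the complement of $U$ may carry a positive proportion of $T(E)$. We use
the subtorus introduced there and work on its cosets one at a time. The
proof takes three lemmas. In them $E$ is fixed, and implied constants may
depend on it.

Let $N_0$ be the intersection of $N$ with the real span of $e_I$, and let
$T_0\subset T$ be the corresponding subtorus. Let $S$ be as in
\eqref{height}. For $x\in T(E)$, let $\fa_j(x)$ be the integral ideal
given by the components of $A_j(x)$ outside $S$. We say that two points
have the same {\em type} if they lie in the same coset of $T_0(E)$ and
have the same ideals $\fa_j$ for all $j\in J$.

\begin{lem}\label{tails}
For $Y\ge1$ there are $O(\ee^YY^{b-1})$ points $x\in T(E)$ with
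$\ell(x)\le Y$. For every $\eta>0$ there are a finite set of types and a
compact set $\Omega\subset T(E_S)$, independent of $Y$, such that all but
$\eta\,\ee^YY^{b-1}$ of these points have one of these types and lie in
$\Omega$.
\end{lem}

\begin{proof}
By \ref{round}, the divisors $A_1'(x),\dots,A_r'(x)$ determine $x$ up to
$O(1)$ choices. By \ref{ideals}, there are $O(\ee^{|\kk|})$ points with
$\beta(x)\in\kk+[0,1)^r$. With \ref{cubes}, this proves the first claim.

Only $O(\ee^{|\kk|-R})$ of these points have $\alpha_{j,w}(x)>R$ for some
$j$ and some $w\in S$. Indeed, one can then subtract from $A_j'(x)$ a
fixed integral divisor of degree $R-O(1)$, supported at $w$, and keep it
effective. So by \ref{cubes}, all but $O(\ee^{Y-R/2}Y^{b-1})$ points with
$\ell(x)\le Y$ satisfy
\[
\lambda(\beta(x))\le R,\qquad\alpha_{j,w}(x)\le R\quad(1\le j\le r,\ w\in S).
\]
These conditions confine $x$ to a compact subset of $T(E_S)$, and the
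ideals $\fa_j(x)$, $j\in J$, to a finite set. If $m\in M$ annihilates
$N_0$, then by \eqref{alpha} and \ref{round} they leave finitely many
values for $x^m$. So finitely many types occur. It remains to take $R$
large.
\end{proof}

Fix a type and a point $x_0$ of this type. Put $\fa_j=\fa_j(x_0)$ for
$j\in J$. Let $\cA$ be the set of tuples $\fa=(\fa_i)_{i\in I}$ of
integral ideals prime to $S$ with the following property: for each
$w\notin S$, the vectors $e_j$ with $1\le j\le r$ and $w\mid\fa_j$
generate a cone of $\Sigma$. Write $\Nm\fa=\prod_{i\in I}\Nm\fa_i$, and
let $[\fa]\in\cC^I$ be the tuple of classes.

\begin{lem}\label{limit}
There is a Haar measure $dg$ on $\cC^I$ with the following property. For
every $G\in C_c(\cC^I)$ the function
\[
\cM_G(y)=\sum_{\fa\in\cA}\frac{G([\fa]-y)}{\Nm\fa},\qquad y\in\R^I,
\]
is bounded and continuous, vanishes when $\min y_i$ is sufficiently
negative, and tends to $\int G\,dg$ as $\min y_i\to+\infty$.
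\end{lem}

\begin{proof}
For the sum over all tuples prime to $S$, this follows from \ref{hecke}
by taking product measures. We pass to $\cA$ by the usual M\"obius
inversion for a fan (compare \cite{Sa}). Write the characteristic
function of $\cA$ as $\sum_{\fb\mid\fa}\mu(\fb)$. The function $\mu$ is
multiplicative and supported on tuples of squarefree ideals. Let $w$ be a
prime which divides no $\fa_j$, $j\in J$. Then $\mu(\fb)=0$ whenever $w$
divides exactly one of the ideals $\fb_i$. Hence
$\sum|\mu(\fb)|/\Nm\fb<\infty$.

By dominated convergence, the assertions carry over to $\cA$, and the
limit measure is multiplied by $\sum\mu(\fb)/\Nm\fb$. This is an
absolutely convergent Euler product. Its factor at $w$ is at least
$(1-q_w^{-1})^{|I|}$, because the trivial tuple belongs to $\cA$. So the
product is positive.
\end{proof}

\begin{lem}\label{equi}
There is a nonzero positive Radon measure $\rho$ on $T_0(E_S)$,
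absolutely continuous with respect to Haar measure, such that for all
$\psi\in C_c(T_0(E_S))$
\[
\sum_{\ell(x)\le Y}\psi(x/x_0)=\ee^YY^{b-1}\Bigl(\int\psi\,d\rho+o(1)\Bigr),
\]
where $x$ runs over the points of the type of $x_0$.
\end{lem}

\begin{proof}
Put $\cC_0=N_0\otimes\cC$. The natural map $\iota:T_0(E_S)\to\cC_0$ is a
covering of an open subgroup. Define
\[
\pr:\cC^I\to\cC_0,\qquad\pr(g)=\sum_{i\in I}e_i\otimes g_i .
\]
The vectors $e_I$ generate a subgroup of finite index in $N_0$, and
multiplication by a positive integer is open on $\cC$. Hence $\pr$ is
open. It vanishes on $V_0\subset\R^I\subset\cC^I$. Let $c_0$ be its value
at the class of $(\fa_i(x_0))_{i\in I}$.

Let $\fa\in\cA$. By the uniqueness in \eqref{alpha}, the points of our
type with $\fa_i(x)=\fa_i$ for all $i\in I$ are the points $x=x_0\tau$
for which $\tau\in T_0(E)$ has divisor
$\sum_{i\in I} e_i\otimes\fa_i\fa_i(x_0)^{-1}$ outside $S$. By the
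definition of $\cC$, these $\tau$ correspond bijectively to the solutions
in $T_0(E_S)$ of
\[
\iota(\tau)=c_0-\pr([\fa]).
\]
By \eqref{height}, we have $\ell(x)=\log\Nm\fa+\varphi(\tau)$. Here
$\varphi$ is a continuous function on $T_0(E_S)$ which does not depend on
$\fa$.

For $\theta\in C_c(\R)$, define a function on $\cC^I$ by
\[
\Psi(g)=\sum_{\iota(\tau)=c_0-\pr(g)}\psi(\tau)\,\ee^{-\varphi(\tau)}\,
\theta\Bigl(\varphi(\tau)+\sum_i\deg g_i\Bigr).
\]
It is continuous and invariant under $V_1$. On its support, both
$\sum(\deg g_i)e_i$ and $\sum\deg g_i$ are bounded. So the support is
compact modulo $V_1$. Hence $\Psi(g)=\int_{V_1}G(g-v)\,dv$ for some
$G\in C_c(\cC^I)$. Since $\pr(\beta^*)=0$ and $|\beta^*|=1$, we obtain
\begin{align*}
\sum_x\psi(x/x_0)\,\theta(\ell(x)-Y)\,\ee^{-\ell(x)}
&=\sum_{\fa\in\cA}\frac{\Psi([\fa]-Y\beta^*)}{\Nm\fa}\\
&=\int_{V_1}\cM_G(Y\beta^*+v)\,dv .
\end{align*}
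By \ref{limit} and Proposition \ref{cone}, this expression divided by
$Y^{b-1}$ tends to a fixed positive multiple of
$\int G\,dg=\int_{\cC^I/V_1}\Psi$.

The homomorphism $g\mapsto(\pr(g),\sum\deg g_i)$ maps $\cC^I/V_1$ onto
the open subgroup $\pr(\cC^I)\times\R$ of $\cC_0\times\R$, and its kernel
is compact. It therefore takes Haar measure to Haar measure. Unfolding
the sum over $\tau$, we see that our limit is
$\int\theta(y)\,dy\cdot\int\psi\,d\rho$. Here $\rho$ is a positive
multiple of $\ee^{-\varphi(\tau)}d\tau$, restricted to the open subgroup
$\iota^{-1}(\pr(\cC^I))$.

We may assume that $\psi\ge0$. Approximation from above and below extends
the limit formula to $\theta(y)=\ee^y\mathbf 1_{[-R,0]}(y)$. By
\ref{tails}, the points with $\ell(x)<Y-R$ contribute
$O(\ee^{Y-R}Y^{b-1})$ to the sum in the lemma. Now let $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fixed}]
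The symmetric function $f_*$ defines a nonzero regular function on the
$F$-variety $\Res_{E/F}T$. For a type with base point $x_0$, consider the
function $f_0(\tau)=f_*(x_0\tau)$ on $\Res_{E/F}T_0$.

If $f_0=0$ identically, then no point of this type lies in $T_U(E)$.
Otherwise choose an archimedean place $v$ of $F$. The zero set of $f_0$
in $\prod_{w|v}T_0(E_w)$ is closed and has Haar measure zero. Its
preimage in $T_0(E_S)$ is therefore a closed $\rho$-null set. So in this
case \ref{equi} remains true when the sum is restricted to $T_U(E)$.

Given $\eta>0$, take the finite set of types and the compact set $\Omega$
from \ref{tails}. For each of these types choose $\psi$ with
$0\le\psi\le1$ such that $\psi(\tau)=1$ whenever $x_0\tau\in\Omega$. We
find that the upper and lower limits of $N_E(U,\cL,B)/\ee^YY^{b-1}$
differ by at most $\eta$. Hence the limit exists.

The set $T(E)$ is Zariski dense in $\Res_{E/F}T$, so $T_U(E)$ contains a
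point $x_0$. For its type we have $f_0(1)\ne0$ and $\rho\ne0$. Hence
$c_E>0$.

If $e_I$ spans $N_\R$, then $T_0=T$, and $f_0\ne0$ for every type. This
gives the last assertion.
\end{proof}

\begin{theo}\label{criterion}
Let $X$ be a split smooth projective toric variety over $F$. Assume that
the number of extensions $E/F$ of degree $d$ with $\Delta_E\le Z$ is
$O(Z^\nu)$. Assume also that there is a $d$-admissible $u$ with
$\kappa u/2>\nu$. Then the conclusion of Theorem \ref{main} holds for $X$,
with $U$ as in \ref{defU}.
\end{theo}

\begin{proof}
For small $\eps$, the series $\sum_E\Delta_E^{-\kappa u/2+\eps}$
converges. Divide \eqref{fields} by $B^a(\log B)^{b-1}$. By
\ref{uniform} and \ref{fixed}, we may pass to the limit term by term.

For $L=-K_X$ the set $J$ is empty. By \ref{fixed}, $c_E$ is then the
leading constant for the whole of $T(E)$. For the standard metric, this
is Peyre's constant by the main theorem of \cite{BT2}.
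\end{proof}

\begin{proof}[Proof of Theorems \ref{main}, \ref{unif} and \ref{powers}]
Put $d_0=d[F:\Q]$. The number of fields of degree $d_0$ with absolute
discriminant at most $Z$ is $O(Z^{(d_0+2)/4})$ by Schmidt \cite{Sch2}.
For $d_0\ge6$ it is $O(Z^{1.564(\log d_0)^2})$ by Lemke Oliver and Thorne
\cite[Theorem 1.1]{LOT}. Each such field carries at most $[F:\Q]$
structures of an extension of $F$. So for every $d_0\ge2$ we may take
$\nu=2.1(\log d_0)^2$.

Let $X$ be Fano, with $n\ge700(\log d_0)^2$. By \ref{adm}, $u=n/55$ is
$d$-admissible. By \ref{third},
\[
\kappa u/2\ge n/330>\nu .
\]
Thus \ref{unif} follows from \ref{uniform}, and \ref{main} follows from
\ref{criterion}.

For $X^l$, take $u=\eta l$ as in \ref{admpow}. The hypothesis of
\ref{criterion} holds as soon as $l>2\log d$ and
$\kappa(\Sigma)\eta l>2\nu$. This proves \ref{powers}.
\end{proof}

\begin{rem}
The same passage to the limit applies to any nonempty set of extensions
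of degree $d$, for example those with a prescribed Galois group. The
series for $c$ is then restricted to this set.
\end{rem}

\section{Appendix: sums and integrals over cones}

We keep the notation $V$, $V_0$, $V_1$, $\beta^*$, $\lambda$, $h$ of
Section 5. The space $V_1$ has dimension $b-1$. We fix a Haar measure
$dv$ on it, which is the counting measure if $b=1$.

\begin{prop}\label{cubes}
Let $Y\ge1$ and $R\ge0$. Let $\kk$ run over the vectors in $\Z_{\ge0}^r$
such that $\kk+[0,1)^r$ meets $V$, $h(\kk)\le Y$ and $\lambda(\kk)\ge R$.
Then
\[
\sum_\kk\ee^{|\kk|}\ll\ee^{Y-R/2}\,Y^{b-1}.
\]
\end{prop}

\begin{proof}
Fix the integers $p=\lfloor Y-h(\kk)\rfloor$ and
$q=\lfloor\lambda(\kk)\rfloor$. The affine space $(Y-p)\beta^*+V_1$ is
defined by the linear equations
\[
\sum\beta_je_j=0,\qquad\beta_j=0\quad(j\in J),\qquad h(\beta)=Y-p .
\]
The vector $\kk$ satisfies them up to $O(q+1)$. So it lies within
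distance $O(q+1)$ of this space. It also lies within distance $O(Y)$ of
the origin. There are $O((q+1)^rY^{b-1})$ such vectors, and each has
$|\kk|\le Y-p-q$. Sum over $p\ge0$ and $q\ge\lfloor R\rfloor$.
\end{proof}

The polytope
\[
\Pi=\{v\in V_1:\ \beta_i^*+v_i\ge0\text{ for all }i\in I\}
\]
is compact and contains a neighborhood of $0$ in $V_1$. In particular,
$\vol(\Pi)>0$.

\begin{prop}\label{cone}
Let $\cM$ be a bounded continuous function on $\R^I$ and $C>0$. Assume
that $\cM(y)=0$ for $\min y_i<-C$, and that $\cM(y)\to\cM_\infty$ as
$\min y_i\to+\infty$. Then, as $Y\to\infty$,
\[
\int_{V_1}\cM(Y\beta^*+v)\,dv=Y^{b-1}\bigl(\vol(\Pi)\,\cM_\infty+o(1)\bigr).
\]
\end{prop}

\begin{proof}
The integral equals $Y^{b-1}\int_{V_1}\cM(Y(\beta^*+v))\,dv$. For
$Y\ge1$ the new integrand is bounded, and it is supported in the compact
set where all $\beta_i^*+v_i\ge-C$. It tends to $\cM_\infty$ in the
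interior of $\Pi$ and to $0$ outside $\Pi$. The claim follows by
dominated convergence.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDLPR} F. Balestrieri, K. Destagnol, J. Lyczak, J. Park and
N. Rome, {\em Counting quadratic points on Fano varieties},
arXiv:2505.17940.

\bibitem{BM} V. V. Batyrev and Yu. I. Manin, {\em Sur le nombre des
points rationnels de hauteur born\'e des vari\'et\'es alg\'ebriques},
Math. Ann. {\bf 286} (1990), 27--43.

\bibitem{BT1} V. V. Batyrev and Yu. Tschinkel, {\em Height zeta functions
of toric varieties}, J. Math. Sci. {\bf 82} (1996), 3220--3239.

\bibitem{BT2} V. V. Batyrev and Yu. Tschinkel, {\em Manin's conjecture
for toric varieties}, J. Algebraic Geom. {\bf 7} (1998), 15--53.

\bibitem{BT3} V. V. Batyrev and Yu. Tschinkel, {\em Tamagawa numbers of
polarized algebraic varieties}, Ast\'erisque {\bf 251} (1998), 299--340.

\bibitem{Ca} C. Casagrande, {\em The number of vertices of a Fano
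polytope}, Ann. Inst. Fourier {\bf 56} (2006), 121--130.

\bibitem{Gao} X. Gao, {\em On Northcott's theorem}, Ph.D. thesis,
University of Colorado, 1995.

\bibitem{GS} G. van der Geer and R. Schoof, {\em Effectivity of Arakelov
divisors and the theta divisor of a number field}, Selecta Math. {\bf 6}
(2000), 377--398.

\bibitem{Gr} R. P. Groenewegen, {\em An arithmetic analogue of Clifford's
theorem}, J. Th\'eor. Nombres Bordeaux {\bf 13} (2001), 143--156.

\bibitem{Gu} Q. Guignard, {\em Counting algebraic points of bounded
height on projective spaces}, J. Number Theory {\bf 170} (2017), 103--141.

\bibitem{He} E. Hecke, {\em Eine neue Art von Zetafunktionen und ihre
Beziehungen zur Verteilung der Primzahlen II}, Math. Z. {\bf 6} (1920),
11--51.

\bibitem{LOT} R. J. Lemke Oliver and F. Thorne, {\em Upper bounds on
number fields of given degree and bounded discriminant}, Duke Math. J.
{\bf 171} (2022); arXiv:2005.14110.

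\bibitem{LR} C. Le Rudulier, {\em Points alg\'ebriques de hauteur
born\'ee}, Ph.D. thesis, Universit\'e de Rennes 1, 2014.

\bibitem{MV} D. Masser and J. D. Vaaler, {\em Counting algebraic numbers
with large height II}, Trans. Amer. Math. Soc. {\bf 359} (2007), 427--445.

\bibitem{McM} P. McMullen, {\em The maximum numbers of faces of a convex
polytope}, Mathematika {\bf 17} (1970), 179--184.

\bibitem{Ni} B. Nill, {\em Gorenstein toric Fano varieties}, Manuscripta
Math. {\bf 116} (2005), 183--210.

\bibitem{Ob} M. \O bro, {\em An algorithm for the classification of
smooth Fano polytopes}, arXiv:0704.0049.

\bibitem{Ra} H. Rademacher, {\em On the Phragm\'en--Lindel\"of theorem
and some applications}, Math. Z. {\bf 72} (1959), 192--204.

\bibitem{Sa} P. Salberger, {\em Tamagawa measures on universal torsors
and points of bounded height on Fano varieties}, Ast\'erisque {\bf 251}
(1998), 91--258.

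\bibitem{Sch1} W. M. Schmidt, {\em Northcott's theorem on heights II. The
quadratic case}, Acta Arith. {\bf 70} (1995), 343--375.

\bibitem{Sch2} W. M. Schmidt, {\em Number fields of given degree and
bounded discriminant}, Ast\'erisque {\bf 228} (1995), 189--195.

\bibitem{Si} J. H. Silverman, {\em Lower bounds for height functions},
Duke Math. J. {\bf 51} (1984), 395--403.

\bibitem{Va} J. D. Vaaler, {\em A geometric inequality with applications
to linear forms}, Pacific J. Math. {\bf 83} (1979), 543--553.

\bibitem{Wi} M. Widmer, {\em Counting points of fixed degree and bounded
height}, Acta Arith. {\bf 140} (2009), 145--168.

\bibitem{Ya} T. Yasuda, {\em Densities of rational points and number
fields}, arXiv:1408.3912.

\end{thebibliography}

\end{document}
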